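\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{obs}{Remark}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The exact cost of a small maximal cluster\\ in high-dimensional critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exponential rate, including the constant, of the probability that critical percolation on a high-dimensional graph has no large cluster. Consider transitive graphs with $n$ vertices that satisfy a triangle condition, such as tori of dimension at least $11$ or hypercubes, and let $N_k$ be the number of clusters with at least $k$ vertices. We prove that, whenever $1\ll k\ll n^{2/3}$,
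\[\PP(N_k=0)=\exp\big(-(2.349\ldots+o(1))\,\EE N_k\big),\]
with an explicit constant that does not depend on the graph. For $k=n^{2/3}/A$ the exponent is of order $A^{3/2}$. Thus the lower tail found by Pittel for the Erd\H{o}s--R\'enyi graph is universal and persists at all scales. The same constant governs large boxes of $\mathbb{Z}^D$ for $D\ge 11$. We also show that $\PP(N_k=0)\le\exp(-\EE N_k)$ for every random graph with independent edges.
\end{abstract}

\section{Introduction}

On a high-dimensional graph with $n$ vertices, the largest cluster $\CC_{\max}$ of critical bond percolation typically has order $n^{2/3}$ vertices. This paper concerns the lower tail
\begin{equation}\label{problem}
\PP(|\CC_{\max}|<k),\qquad k=n^{2/3}/A,\quad A\text{ large}.
\end{equation}

For the Erd\H{o}s--R\'enyi graph, Pittel \cite{Pittel} showed by enumeration that if first $n\to\infty$ and then $A\to\infty$, the logarithm of \eqref{problem} is asymptotic to a constant multiple of $-A^{3/2}$. The martingale method of Nachmias and Peres \cite{NP} is more flexible, but gives a bound that is polynomial in $A$. De Ambroggio \cite{DA} proved the upper bound $\exp(-cA^{3/2})$, with $A$ allowed to grow with $n$, for the Erd\H{o}s--R\'enyi graph and for percolation on random regular graphs. He conjectured that it holds generally for critical models whose largest clusters have order $n^{2/3}$.

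In these models the unexplored part of the graph is described by a few numbers. This fails on graphs with geometry, such as the torus or the hypercube, and the quantitative bounds on \eqref{problem} that we know of there are polynomial in $A$ \cite{BCHSS1,HH,Htight}. Scaling limits have recently been proved for both of these graphs \cite{BBN,BN}. Together with Pittel's theorem they determine the iterated limit, but they give no information when $A$ grows with $n$ at a prescribed rate. The difficulty is that \eqref{problem} is exponentially small, so properties that hold with high probability need not survive the conditioning.

We determine the logarithm of \eqref{problem} to first order for a class of graphs that contains these examples, in the whole range $1\ll A\ll n^{2/3}$.

\subsection{Main results}

Let $G=(V,E)$ be a connected vertex-transitive graph with $n$ vertices and degree $d$, and fix $o\in V$. For bond percolation with parameter $p$, let $\CC(x)$ be the vertex set of the cluster of $x$. Put
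\[\tau_p(x,y)=\PP_p(y\in\CC(x)),\qquad \chi(p)=\EE_p|\CC(o)|,\qquad \nabla_p(x,y)=\sum_{v,w}\tau_p(x,v)\tau_p(v,w)\tau_p(w,y).\]
Consider a sequence of such graphs with $n\to\infty$, each with a parameter $p_c$. We call it a \emph{mean-field sequence} if there are a constant $K$ and a sequence $\delta_i\to0$ such that, for each graph in the sequence and each $s\in(0,1]$:
\begin{itemize}
\item[(H1)] $p_c\le 1-1/K$, \ $\chi(p_c)\ge n^{1/3}/K$, \ and \ $\chi((1-s)p_c)\le K/s$;
\item[(H2)] the vertices can be listed as $x_1,\dots,x_n$ so that $\nabla_{(1-s)p_c}(o,x_i)\le\delta_i+K/(s^3n)$.
\end{itemize}
Condition (H2) is a finite-graph form of the open triangle condition. It does not require the triangle diagram to be small. As we check in Section \ref{examples}, published results give the following examples:
\begin{itemize}
\item the tori $(\mathbb{Z}/r\mathbb{Z})^D$ with $r\to\infty$ and $p_c=p_c(\mathbb{Z}^D)$, for the nearest-neighbour model with $D\ge11$ and for sufficiently spread-out models with $D>6$;
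\item hypercubes, complete graphs and all other Hamming graphs, with $p_c$ as defined in \cite{BCHSS1}.
\end{itemize}

Let $N_k$ be the number of clusters with at least $k$ vertices. Let $\lambda_*=0.85403\ldots$ be the positive root of
\[\sum_{j\ge1}\frac{\lambda^j}{j!\,(2j-1)}=1,\qquad\text{so that}\quad e^{\lambda_*}=2.349\ldots\]

\begin{thm}\label{main}
Consider a mean-field sequence. Let $k\to\infty$ with $k=o(n^{2/3})$, and let $p=p_c(1+o(k^{-1/2}))$. Then
\[\PP_p(|\CC_{\max}|<k)=\exp\big(-(e^{\lambda_*}+o(1))\,\EE_pN_k\big),\]
and
\[\EE_pN_k=(1+o(1))\frac{n}{3k}\,\PP_p(|\CC(o)|\ge k)=\Theta(nk^{-3/2}).\]
\end{thm}

The range of $p$ contains the critical window $p=p_c(1+O(n^{-1/3}))$. Since $n$ may be arbitrarily large compared with $k$, the theorem also has an infinite-volume form.

\begin{cor}\label{lattice}
Consider critical percolation on $\mathbb{Z}^D$, where $D\ge11$, or $D>6$ and the model is sufficiently spread out. Let $F_r(k)$ be the probability that its restriction to $\{1,\dots,r\}^D$ has no cluster with $k$ or more vertices. Then, as $k\to\infty$,
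\[-\lim_{r\to\infty}r^{-D}\log F_r(k)=(e^{\lambda_*}+o(1))\;\EE\big[|\CC(0)|^{-1};\,|\CC(0)|\ge k\big].\]
\end{cor}

With $1$ in place of $e^{\lambda_*}$, the upper bound holds without any assumption.

\begin{thm}\label{general}
Let the edges of a finite graph be open independently, with arbitrary probabilities. Let $\mathcal{A}$ be a family of vertex sets that is closed under taking supersets, and let $N$ be the number of clusters in $\mathcal{A}$. Then $\PP(N=0)\le e^{-\EE N}$. In particular, $\PP(|\CC_{\max}|<k)\le e^{-\EE N_k}$.
\end{thm}

\begin{obs}
Suppose that the cluster $\CC$ of a uniformly chosen vertex satisfies $1/K\le\sqrt j\,\PP(|\CC|\ge j)\le K$ for $1\le j\le n^{2/3}$. Counting clusters of size between $k$ and $4K^4k$ gives $\EE N_k\ge cA^{3/2}$ for $4K^4\le A\le n^{2/3}$. So Theorem \ref{general} gives the bound conjectured in \cite{DA} for every model with independent edges and a mean-field volume tail.
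\end{obs}

\begin{obs}
For $\mathbb{G}(n,1/n)$ one has $\PP(|\CC(o)|\ge k)\sim\sqrt{2/(\pi k)}$, and the exponent in Theorem \ref{main} is $-(0.6247\ldots+o(1))A^{3/2}$. We do not obtain Pittel's lower-order terms, and we do not treat $|p/p_c-1|$ of order $k^{-1/2}$.
\end{obs}

\subsection{Related work}

The upper tail of $|\CC_{\max}|$ has received more attention; see \cite{Pittel,DAR} and the references in \cite{DA}. Universal forms for both tails were proposed and tested numerically by Zhu, Xu, Saberi and Deng \cite{ZXSD}. The number $\lambda_*$ also occurs in the work of Cs\'aki, Erd\H{o}s and R\'ev\'esz \cite{CER} on the longest excursion of a random walk. The gap between Theorems \ref{main} and \ref{general} reflects a rigidity of cluster sizes, which Janson and Spencer \cite{JS} observed for the Erd\H{o}s--R\'enyi graph.

Several ideas in the proofs have precedents. Lemma \ref{linear} is a finite version of the indistinguishability argument of Lyons and Schramm \cite{LS}. Lemma \ref{pin} is modelled on the pinning lemmas used in the cavity method \cite{Montanari,CKPZ}. The entropy comparison (T5) below comes from Dewan and Muirhead \cite{DM} and Hutchcroft \cite{Hmf}. The proof of Theorem \ref{general} resembles the proof of Janson's inequality by Boppana and Spencer \cite{BS}.

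We also need first-order asymptotics for the cluster volume (Proposition \ref{size}). For results of this kind on $\mathbb{Z}^D$, see Hara and Slade \cite{HS} and Blanc-Renaudie and Hutchcroft \cite{BH}. We include a proof under (H1) and (H2). It turns a differential inequality \cite{BA} into an asymptotic equation, in the spirit of \cite{Hhier}.

\subsection{Notation and structure of the paper}

\paragraph{Notation.} Limits are taken as $n\to\infty$, and $n$ is always assumed large. The letters $c,C$ denote positive constants that do not depend on $n$. A sum $\sum_\CC$ runs over all clusters. For $y:V\to\mathbb{R}$ we write $y(S)=\sum_{v\in S}y(v)$. Powers of $\tau$ are matrix powers, so $\nabla=\tau^3$.

For $W\subseteq V$, let $\CC^W(x)$ be the cluster of $x$ formed by the open edges inside $W$. It is empty if $x\notin W$. Let $P_W$ be the law of percolation on the graph induced by $W$, and let $P_W(S)$ be the probability that $S$ is one of its clusters. We couple all parameters through independent uniform labels $U_e\in[0,1]$, calling $e$ \emph{$p$-open} if $U_e\le p$.

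\paragraph{Structure of the paper.} Section \ref{secmain} proves Theorem \ref{main} and Corollary \ref{lattice}. Section \ref{secgeneral} proves Theorem \ref{general} and can be read on its own.

\subsection{Some useful tools}

Besides the Harris inequality, we use the following standard facts.
\begin{itemize}
\item[(T1)] Given $\CC(x)=S$ and the edges meeting $S$, the other edges have law $P_{V\setminus S}$. So for $f,g\ge0$ with $g$ increasing,
\[\EE[f(\CC(x))g(\CC(x'));\,\CC(x)\ne\CC(x')]\le\EE f(\CC(x))\,\EE g(\CC(x')),\]
and similarly for three clusters.
\item[(T2)] The inequalities of Aizenman and Newman \cite{AN} give $\chi'\le d\chi^2$ and
\[\EE|\CC(o)|^2\le\chi^3,\qquad \EE|\CC(o)|^3\le3\chi^5,\qquad \EE[|\CC(x)|;\,v\in\CC(x)]\le\chi\,\tau^2(x,v).\]
\item[(T3)] For $W'\subseteq W$, the BK inequality gives $\EE|\CC^W(x)\setminus\CC^{W'}(x)|\le\chi\sum_{v\in W\setminus W'}\tau(x,v)$.
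\item[(T4)] Let $p'<p$. Condition on the $p'$-clusters of some given vertices, and let $S$ be their union. A vertex $v\notin S$ is joined to $S$ by a $p$-open path with conditional probability at most $\frac{p-p'}{1-p'}\sum_{w\in S}\sum_{z\sim w}\tau_p(z,v)$. To see this, consider the last edge by which the path leaves $S$.
\item[(T5)] Let $\mu',\mu$ be the laws of $\CC^W(x)$ at parameters $p',p$. Exploring a cluster $\CC$ reveals at most $d|\CC|$ edges, so the chain rule for relative entropy gives
\[\mathrm{KL}:=\sum_S\mu'(S)\log\frac{\mu'(S)}{\mu(S)}\le d\chi(p')\frac{(p-p')^2}{p(1-p)}.\]
Moreover $\mu(\mathcal E)\le2\mu'(\mathcal E)+2\,\mathrm{KL}$ for every event $\mathcal E$, and $\mu'\{S:\mu'(S)>J\mu(S)\}\le \mathrm{KL}/(\log J-1)$ for $J>e$. These follow from $z\log z-z+1\ge\max\{(\sqrt z-1)^2,\,z(\log z-1)\}$.
\end{itemize}

\section{Proof of Theorem \ref{main}}\label{secmain}

Throughout this section $\sigma=k^{-1/2}$. Thus $\sigma\to0$ and $n\sigma^3=A^{3/2}\to\infty$.

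\subsection{Heuristic derivation of the rate}

The cluster sizes add up to $n$, so for every $\lambda$,
\[\PP(|\CC_{\max}|<k)=e^{-\lambda n/k}\,\EE\prod_\CC e^{\lambda|\CC|/k}\one_{\{|\CC|<k\}}.\]
Suppose that the clusters formed a Poisson process, constrained only by their total size. Optimizing over $\lambda$ would then give
\[\log\PP(|\CC_{\max}|<k)\approx\min_\lambda\;\EE\sum_\CC\Big(e^{\lambda|\CC|/k}\one_{\{|\CC|<k\}}-1-\lambda|\CC|/k\Big).\]
For a mean-field size distribution the right side is about $-e^{\lambda_*}\EE N_k$.

To make this rigorous we replace the constraint by a penalty and work under the penalized measure. There the probability that a set $S$ is a cluster is multiplied by its own penalty and by a factor $e^{\Phi(S)}$, which measures what the rest of the graph gains from the removal of $S$. The formula above amounts to $\Phi(S)\approx\lambda|S|/k$. We prove this in three steps. First, once a few random clusters have been revealed, $\Phi$ is almost additive on adjacent clusters. Second, an almost additive function of clusters is close to a sum $y(S)$ of vertex weights. Third, each vertex lies in exactly one cluster, and by convexity this forces $y(S)\approx\lambda|S|/k$.

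\subsection{Reduction to three propositions}

For $\varphi\ge0$ put $Z_p(\varphi)=\EE_p\exp(-\sum_\CC\varphi(|\CC|))$. For $t\ge0$ and $b\in[1/2,1]$ define
\[\varphi_{t,b}(j)=t\,(j/k-b)_+,\qquad \Gamma(t,b)=\min_{0\le\lambda\le t}\int_0^\infty\big(e^{\lambda x-t(x-b)_+}-1-\lambda x\big)x^{-5/2}\,dx.\]

\begin{prop}\label{size}
Every subsequence has a further subsequence, and a number $a\in(0,\infty)$, along which
\[\sigma^{-1}\EE_pf(|\CC(o)|/k)\to a\int_0^\infty f(x)x^{-3/2}\,dx\]
for all $p=p_c(1+o(\sigma))$ and all piecewise continuous $f$ with $|f(x)|\le C(x\wedge1)$.
\end{prop}

\begin{prop}\label{soft}
Along such a subsequence, $\log Z_p(\varphi_{t,b})=(a\Gamma(t,b)+o(1))\,n\sigma^3$ for fixed $t,b$ and $p=p_c(1+o(\sigma))$.
\end{prop}

\begin{prop}\label{hard}
For every $\eps\in(0,1/2)$ there are $t>0$ and $b\in(1-\eps,1)$ such that, for $p\le(1+\sigma)p_c$,
\[\PP_p(|\CC_{\max}|<k)\ge Z_p(\varphi_{t,b})\,e^{-\eps n\sigma^3}.\]
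\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to work along a subsequence given by Proposition \ref{size}. That proposition yields $\EE_pN_k\sim\frac23an\sigma^3$ and $\PP_p(|\CC(o)|\ge k)\sim2a\sigma$, which proves the second assertion. Let
\[g(\lambda)=\int_0^\infty\big(e^{\lambda x}\one_{\{x<1\}}-1-\lambda x\big)x^{-5/2}\,dx=\sum_{j\ge0}\frac{\lambda^j}{j!\,(j-3/2)}.\]
This function is convex. The series shows that $g'(\lambda_*)=0$ and $\lambda g'(\lambda)-\frac32g(\lambda)=e^\lambda$. Hence $\min g=g(\lambda_*)=-\frac23e^{\lambda_*}$.

For the upper bound, note that $\PP_p(|\CC_{\max}|<k)\le Z_p(\varphi_{t,1})$ and $\limsup_{t\to\infty}\Gamma(t,1)\le g(\lambda_*)$. For the lower bound, dropping the exponential term for $x>b$ and rescaling gives $\Gamma(t,b)\ge b^{-3/2}g(\lambda_*)$. Propositions \ref{soft} and \ref{hard} now give
\[\log\PP_p(|\CC_{\max}|<k)\sim a\,g(\lambda_*)\,n\sigma^3\sim-e^{\lambda_*}\EE_pN_k.\qedhere\]
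\end{proof}

\subsection{Preliminary estimates and proof of Proposition \ref{hard}}

\begin{lem}\label{apriori}
The following hold.
\begin{itemize}
\item[(a)] $1-o(1)\le p_cd\le4K$, and $\chi((1-s)p_c)\ge1/(5Ks)$ for $n^{-1/3}\le s\le1$.
\item[(b)] $\PP_p(|\CC(o)|\ge j)\le Cj^{-1/2}$ for all $j>0$ if $p\le p_c$, and for $0<j\le k$ if $p\le(1+\sigma)p_c$.
\item[(c)] Fix $\eta>0$ and let $q=(1-\eta\sigma)p_c$. Then $\nabla_q\le C$. For each $\gamma>0$ there is an integer $R(\gamma)$ such that at most $R(\gamma)$ vertices $v$ have $\nabla_q(o,v)>\gamma$. Also $\tau_q^4(o,o)=o(1/\sigma)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $p_cd/2\le\chi(p_c/2)\le2K$, and $\chi(p)\le1/(1-pd)$ when $pd<1$. Integrating $\chi'\le d\chi^2$ gives $1/\chi((1-s)p_c)\le Kn^{-1/3}+4Ks$.

(b) We may assume $j\ge4$ and $p\ge p_c$. Apply (T5) with $p'=(1-j^{-1/2})p_c$. Both $\mathrm{KL}$ and $\PP_{p'}(|\CC(o)|\ge j)$ are at most $C\chi(p')/j\le Cj^{-1/2}$.

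(c) The first two claims follow from (H2), since $n\sigma^3\to\infty$. They imply that $\tau_q^4(o,o)=\sum_v\tau_q(o,v)\nabla_q(v,o)\le\gamma\chi(q)+CR(\gamma)$ for every $\gamma$.
\end{proof}

Let $p\le(1+\sigma)p_c$. Let $\varphi$ be convex, zero on $[0,k/2]$, and of slope at most $t/k$. Define
\[Z(W)=E_{P_W}\big[e^{-\sum_\CC\varphi(|\CC|)}\big],\qquad Q_W=\frac{e^{-\sum_\CC\varphi(|\CC|)}}{Z(W)}\,P_W,\qquad \Phi_W(S)=\log\frac{Z(W\setminus S)}{Z(W)}\quad(S\subseteq V).\]
Since $\varphi$ is superadditive, $\sum_\CC\varphi(|\CC|)$ is an increasing function of the configuration. By the Harris inequality, $Q_W$ is therefore stochastically dominated by $P_W$. By (T1), the $Q_W$-probability that $S$ is a cluster is
\begin{equation}\label{cavity}
Q_W(S)=P_W(S)\,e^{\Phi_W(S)-\varphi(|S|)},
\end{equation}
and on this event the rest of the configuration has law $Q_{W\setminus S}$.

\begin{lem}\label{lip}
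There is $L=C\sqrt{1+t}$, with $C$ independent of $\varphi$, such that
\[0\le\Phi_W(S\cup\{v\})-\Phi_W(S)\le L/k\qquad\text{and}\qquad|\partial_p\log Z_p(\varphi)|\le Lnd/k.\]
\end{lem}

\begin{proof}
Give each edge its own parameter $p_e\le p$. Fix $e=xx'$, and let $Z^0$ and $Q^0$ be the partition function and the penalized measure when $p_e=0$. Then $Z=Z^0(1-p_e\pi_e)$, where $\pi_e$ is the $Q^0$-expectation of $1-e^{-Y}$ and $Y\ge0$ is the increase in the penalty when $e$ is opened.

We have $Y=0$ unless $\CC(x)\ne\CC(x')$ and one of these clusters has at least $k/4$ vertices. Also $Y$ is at most $t/k$ times the size of the other cluster. Condition on the first cluster and use stochastic domination twice. By Lemma \ref{apriori}(b),
\[0\le\pi_e\le2\,\PP_p(|\CC(o)|\ge k/4)\;\EE_p\big[1\wedge t|\CC(o)|/k\big]\le C\sqrt{1+t}/k.\]
As $p$ is bounded away from $1$, it follows that $0\le-\partial_{p_e}\log Z\le C\sqrt{1+t}/k$. Summing over all edges gives the second claim. Lowering the parameters of the edges at $v$ to zero gives the first, since $pd\le C$.
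\end{proof}

\begin{proof}[Proof of Proposition \ref{hard}]
Take $i_0$ large. For $i\ge i_0$ let
\[\varphi_i(j)=\sum_{r=i_0}^i8^r\,(j/k-1+2^{-r})_+ .\]
Then $\varphi_{i_0}=\varphi_{t,b}$ with $t=8^{i_0}$ and $b=1-2^{-i_0}$. Since $\varphi_i(j)\to\infty$ for $j\ge k$, we have $\lim_iZ_p(\varphi_i)\le\PP_p(|\CC_{\max}|<k)$.

Lemma \ref{lip} applies to $\varphi_i$ with $L\le C3^i$. If $x=|S|/k\ge1-2^{-i-1}$, then $\varphi_i(|S|)\ge4^ix/2$. For such $S$, formula \eqref{cavity} for the penalty $\varphi_i$ gives
\[Q_V(S)\le P_V(S)\,e^{(C3^i-4^i/2)x}\le P_V(S)\,e^{-4^i/8}.\]
By Jensen's inequality and Lemma \ref{apriori}(b),
\[\log\frac{Z_p(\varphi_i)}{Z_p(\varphi_{i+1})}\le\sum_SQ_V(S)\,(\varphi_{i+1}-\varphi_i)(|S|)\le8^{i+1}e^{-4^i/8}\sum_{|S|\ge k/2}P_V(S)\frac{|S|}{k}\le C8^ie^{-4^i/8}\,n\sigma^3.\]
The sum over $i\ge i_0$ is at most $\eps n\sigma^3$ when $i_0$ is large.
\end{proof}

\subsection{Almost additive functions of clusters}

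Fix $\eta>0$ and let $q=(1-\eta\sigma)p_c$. In this subsection, and whenever $q$ is in use below, $\tau,\chi,\nabla$ refer to $q$ and constants may depend on $\eta$. For $u\ge0$ let $q_u=(1-u\sigma)q$. Let $\CC_u(x)$ be the $q_u$-cluster of $x$, and put $\chi_u=\chi(q_u)$. By (H1) and Lemma \ref{apriori}(a),
\[\frac{c}{(1+u)\sigma}\le\chi_u\le\frac{C}{(1+u)\sigma}.\]
We average over pairs of adjacent clusters using the notation
\[\langle F\rangle_u=\frac1{nd}\sum_x\sum_{x'\sim x}\EE[F;\,S\ne S'],\qquad\text{where }S=\CC_u(x),\ S'=\CC_u(x').\]

Call a real function $\Lambda$ on subsets of $V$ \emph{admissible} if $\Lambda(\emptyset)=0$ and $|\Lambda(S)-\Lambda(S')|\le|S\triangle S'|$. Its failure to be additive on disjoint sets is measured by
\[I=I(S,S')=\Lambda(S\cup S')-\Lambda(S)-\Lambda(S'),\qquad\text{and}\qquad|I|\le2(|S|\wedge|S'|).\]

\begin{lem}\label{linear}
Let $\Lambda$ be admissible. It may depend on $n$, and it may be random provided that it is independent of the labels. Suppose that
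\begin{equation}\label{additive}
\big\langle\one_{\{|I|>\eps k\}}\big\rangle_u=o(\sigma^2)\qquad\text{for all fixed }u\ge0\text{ and }\eps>0.
\end{equation}
Then there is $y:V\to[-1,1]$, determined by $\Lambda$, such that
\begin{equation}\label{conclusion}
\frac1n\sum_x\EE\big|\Lambda(\CC_0(x))-y(\CC_0(x))\big|=o(1/\sigma).
\end{equation}
\end{lem}

\begin{proof}
Write $\rho(S)=\Lambda(S)/|S|\in[-1,1]$. For non-empty $T\subseteq S$ we have
\begin{equation}\label{rho}
|\rho(S)-\rho(T)|\le2|S\setminus T|/|S|.
\end{equation}

\emph{Step 1: fragmentation.} As $u$ increases, edges close one at a time. Sometimes this \emph{splits} a cluster into two parts $S,S'$, both inside some $q$-cluster $\CC$. Let $F(S,S')\ge0$ be symmetric and let $\ell$ be fixed. Integrating over the label of the splitting edge gives
\begin{equation}\label{splits}
\EE\sum_{\text{splits up to time }\ell}|\CC|\,F(S,S')=\frac{q\sigma nd}{2}\int_0^\ell\frac{\big\langle|\CC_0(x)\cup\CC_0(x')|\,F\big\rangle_u}{1-q_u}\,du.
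\end{equation}
Here we used that $\CC_0(x)\cup\CC_0(x')$ does not depend on the label of $xx'$. The factors $qd$ and $1-q_u$ are of order one. By (T4),
\begin{equation}\label{grow}
\EE\big[|\CC_0(x)|\bigm|S\big]\le C(1+u)|S|,\qquad\EE\big[|\CC_0(x)\cup\CC_0(x')|\bigm|S,S'\big]\le C(1+u)(|S|+|S'|).
\end{equation}

Let $\alpha_\ell=\frac\sigma n\,\EE\big[\sum_{\text{splits up to time }\ell}|\CC|\,|I|\bigm|\Lambda\big]$. By \eqref{splits} and \eqref{grow},
\[\EE\alpha_\ell\le C(1+\ell)\,\sigma^2\int_0^\ell\big\langle(|S|+|S'|)|I|\big\rangle_u\,du.\]
Since $(|S|+|S'|)|I|\le4|S||S'|$, the integrand is $O(k)$ by (T1). The event $|I|\le\eps k$ contributes at most $4\chi\,\EE[|\CC_0(o)|\wedge\eps k]\le C\sqrt\eps\,k$ to it. By Cauchy--Schwarz, (T1), (T2) and \eqref{additive}, the event $|I|>\eps k$ contributes at most $4\chi^3\,o(\sigma)=o(k)$. Hence $\EE\alpha_\ell\to0$ for every fixed $\ell$.

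The left side of \eqref{conclusion} is at most $2\chi$ for any $\Lambda$ and $y$. So it suffices to prove the following. For every small $\eps>0$ there is $\ell$ such that, for large $n$ and every deterministic admissible $\Lambda$ with $\alpha_\ell\le\eps$, some $y$ makes the left side of \eqref{conclusion} at most $C\eps/\sigma$. In the rest of the proof, $C$ does not depend on $\eps$ or $\ell$, and $C_\eps$ does not depend on $\ell$.

\emph{Step 2: at some time, adjacent clusters have close values of $\rho$.} For a $q$-cluster $\CC$, consider the sum of $\Lambda(T)^2/|T|$ over the $q_u$-clusters $T\subseteq\CC$. It stays in $[0,|\CC|]$. At a split it increases by
\[\frac{|S||S'|}{|S|+|S'|}(\rho(S)-\rho(S'))^2+\frac{(\Lambda(S)+\Lambda(S'))^2-\Lambda(S\cup S')^2}{|S|+|S'|}\ \ge\ \frac{|S|\wedge|S'|}{2}(\rho(S)-\rho(S'))^2-2|I|.\]
Sum over splits, multiply by $|\CC|$ and sum over $\CC$. Since $\EE\sum_\CC|\CC|^2=n\chi$ and $\alpha_\ell\le1$, formula \eqref{splits} gives
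\[\int_0^\ell\big\langle|\CC_0(x)|\,(|S|\wedge|S'|)\,(\rho(S)-\rho(S'))^2\big\rangle_u\,du\le Ck.\]
Fix $u\in[1,\ell]$ at which the integrand is at most $Ck/(u\log\ell)$, and put $\xi=\chi_u^2\ge ck/u^2$. For any two vertices $x,x'$, with $q_u$-clusters $S,S'$, define
\[\beta_\theta(x,x')=\EE\big[|\CC_0(x)|;\ S\ne S',\ |S|\wedge|S'|\ge\eps^2\xi,\ |\rho(S)-\rho(S')|>\theta\big].\]
By the choice of $u$,
\begin{equation}\label{edges}
\frac1{nd}\sum_x\sum_{x'\sim x}\beta_\eps(x,x')\le\frac{Cu}{\eps^4\log\ell}.
\end{equation}

\emph{Step 3: moving the two vertices apart.} We find for each $x$ a vertex $x^*$ such that
\begin{equation}\label{apart}
\nabla(x,x^*)\le\eps^4\qquad\text{and}\qquad\frac1n\sum_x\beta_{2\eps}(x,x^*)\le\frac{C_\eps u}{\log\ell}+o(1).
\end{equation}
Let $R=R(\eps^4)$. If $d>2R$, at least half of the neighbours of $x$ satisfy the first condition. We choose the one with the smallest $\beta_\eps$ and use \eqref{edges}.

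Suppose that $d\le2R$. As $G$ is connected, some $x^*$ satisfying the first condition is joined to $x$ by a simple path $x=z_0,\dots,z_r=x^*$ with $r\le R$. By (T1) and Lemma \ref{apriori}(b), the path meets three distinct $q_u$-clusters of size at least $\eps^3\xi/(2R)$ with probability $O(\sigma^3)$. By H\"older's inequality and (T2), this event contributes $O(\chi^{5/3}\sigma^2)=o(1)$ to $\beta_{2\eps}(x,x^*)$.

Consider any other configuration counted by $\beta_{2\eps}(x,x^*)$. Let $i$ be the last index with $z_i\in S$, and let $i'$ be the first later index with $z_{i'}\in S'$. Multiply by $q_u$ the labels of the path edges between $z_{i+1}$ and $z_{i'}$, so that these edges become $q_u$-open. The $q_u$-cluster of $z_i$ is still $S$. That of $z_{i+1}$ is now $S'$ together with at most $\eps^3\xi/2$ further vertices. The $q$-cluster of $z_i$ contains the old $\CC_0(x)$. By \eqref{rho}, the new configuration is counted by $\beta_\eps(z_i,z_{i+1})$.

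For fixed $i,i'$ this map is injective, with Jacobian at least $q_u^R\ge(4R)^{-R}$. Hence
\[\beta_{2\eps}(x,x^*)\le R(4R)^R\sum_{i<r}\beta_\eps(z_i,z_{i+1})+o(1).\]
Each edge lies on at most $C_\eps$ of the $n$ paths, so \eqref{apart} follows from \eqref{edges}.

\emph{Step 4: making the two clusters independent.} Let $T$ be the $q_u$-cluster of $x^*$ for an independent family of labels. Let $T'\subseteq T$ be the cluster of $x^*$ for those labels inside $V\setminus\CC_0(x)$. On the event $x^*\notin\CC_0(x)$, the triple $(\CC_0(x),\CC_u(x),T')$ has the law of $(\CC_0(x),\CC_u(x),\CC_u(x^*))$. By (T3) and (T2),
\[\EE\big[|\CC_0(x)|\,|T\setminus T'|\big]\le\chi\chi_u\nabla(x,x^*)\le\eps^4\chi\chi_u.\]
If $|T|\ge2\eps^2\xi$ and $|T\setminus T'|\le\eps^3\xi$, then $|T'|\ge\eps^2\xi$, and $|\rho(T)-\rho(T')|\le\eps$ by \eqref{rho}. With $S=\CC_u(x)$, Markov's inequality therefore gives
\[\EE\big[|\CC_0(x)|;\ |S|\ge\eps^2\xi,\ |T|\ge2\eps^2\xi,\ |\rho(S)-\rho(T)|>3\eps\big]\le\eps\chi/\chi_u+\beta_{2\eps}(x,x^*).\]
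Next,
\[\chi_u=\EE|T|\le\EE[|T|\wedge2\eps^2\xi]+4\xi\,\PP(|T|\ge2\eps^2\xi)+\EE|T|^2/(4\xi).\]
The first term is at most $C\eps\chi_u$ and the last is at most $\chi_u/4$. So $\PP(|T|\ge2\eps^2\xi)\ge1/(8\chi_u)$ for small $\eps$. Since $T$ is independent of the original labels, some value $y(x)$ of $\rho(T)$ satisfies
\[\EE\big[|\CC_0(x)|;\ |S|\ge\eps^2\xi,\ |\rho(S)-y(x)|>3\eps\big]\le8\eps\chi+8\chi_u\beta_{2\eps}(x,x^*).\]
By \eqref{grow} and Lemma \ref{apriori}(b), we also have $\EE[|\CC_0(x)|;\,|S|<\eps^2\xi]\le Cu\eps\chi_u\le C\eps/\sigma$. Take $\ell$ so large that $C_\eps/\log\ell\le\eps$ in \eqref{apart}. Then
\[\frac1n\sum_x\EE\big[|\CC_0(x)|\,|\rho(\CC_u(x))-y(x)|\big]\le C\eps/\sigma.\]
Finally, each $q$-cluster $\CC$ satisfies
\[|\Lambda(\CC)-y(\CC)|\le\sum_{\text{splits in $\CC$ up to time }u}|I|+\sum_{x\in\CC}|\rho(\CC_u(x))-y(x)|.\]
Multiply by $|\CC|/n$, sum over $\CC$ and take expectations. The left side of \eqref{conclusion} is then at most $(\alpha_\ell+C\eps)/\sigma$, as required.
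\end{proof}

\subsection{Proof of Proposition \ref{size}}

Write $X=|\CC(o)|/k$. We first show that the sizes of two adjacent large clusters are asymptotically independent.

\begin{lem}\label{factor}
Let $f,\tilde f,g$ be $1$-Lipschitz functions that vanish at $0$ and may depend on $n$. Suppose that $\EE_qf(X)$, $\EE_q\tilde f(X)$ and $\EE_qg(X)$ are all at least $c\sigma$. Then the ratio
\[\mathcal R(f,g)=\frac{\langle f(|S|/k)\,g(|S'|/k)\rangle_0}{\EE_qf(X)\,\EE_qg(X)}\]
satisfies $\mathcal R(f,g)-\mathcal R(\tilde f,g)\to0$.
\end{lem}

\begin{proof}
Let $F_x(S)=(\sigma d)^{-1}\sum_{x'\sim x}\EE_q\,g(|\CC^{V\setminus S}(x')|/k)$, so that $|F_x|\le\sigma\chi\le C$. By (T1), the numerator of $\mathcal R(f,g)$ equals
\begin{equation}\label{num}
\frac\sigma n\sum_x\EE_q\big[f(|\CC(x)|/k)\,F_x(\CC(x))\big].
\end{equation}
Let $B(x)=\{v:\nabla(x,v)>\gamma\}$. By (T3) and (T2), replacing $F_x(\CC(x))$ with $F_x(\CC(x)\cap B(x))$ changes \eqref{num} by at most
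\begin{equation}\label{tail}
C\sigma^2\max_{x,x'}\sum_{v\notin B(x)}\tau^2(x,v)\,\tau(x',v).
\end{equation}
Apply (T4) with $p'=(1-s)p_c$, where $s>0$ is fixed. It gives $\tau(x',v)\le\tau_{p'}(x',v)+\sum_z\pi(z)\tau(z,v)$, where $0\le\pi\le Cs$ and $\sum_z\pi(z)\le Cs\chi(p')\le C$. Since $\tau^2\le\nabla$, the sum in \eqref{tail} is at most
\[\gamma K/s+\sum_z\pi(z)\nabla(x,z)\le\gamma K/s+C\eps+CsR(\eps)\]
for any $\eps>0$. Given $\eps$, choose $s$ and then $\gamma$ so that \eqref{tail} is at most $C\eps\sigma^2$.

The relation $v\in B(x)$ is symmetric and $|B(x)|\le R(\gamma)$. So $\Lambda(S)=c_\gamma\sum_{x\in S}F_x(S\cap B(x))$ is admissible for a small constant $c_\gamma>0$. For this $\Lambda$, the quantity $|I|$ is at most a constant times the number of pairs $v\in S$, $v'\in S'\cap B(v)$. By (T1), (T2) and Cauchy--Schwarz,
\[\big\langle|S||S'||I|\big\rangle_u\le C\chi^2\max_{x,x'}\sum_v\sum_{v'\in B(v)}\tau^2(x,v)\,\tau^2(x',v')\le CR(\gamma)\chi^2\tau^4(o,o)=O(\sigma^{-3}).\]
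If $|I|>\eps'k$ then $|S||S'||I|\ge(\eps'k)^3/4$, so \eqref{additive} holds by Markov's inequality.

Let $y$ be given by Lemma \ref{linear}. After the replacement, \eqref{num} equals $\frac{\sigma}{c_\gamma n}\EE_q\sum_\CC f(|\CC|/k)\Lambda(\CC)$. Since $|f(|\CC|/k)|\le|\CC|/k$, this is
\[\frac{\sigma}{c_\gamma n}\,\EE_q\sum_\CC f(|\CC|/k)\,y(\CC)+o(\sigma^2)=\frac{\sigma\,y(V)}{c_\gamma n}\,\EE_qf(X)+o(\sigma^2),\]
where we used transitivity. The function $y$ does not depend on $f$. Hence $|\mathcal R(f,g)-\mathcal R(\tilde f,g)|\le C\eps+o(1)$, and $\eps$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
Let $f_h(x)=xe^{-hx}$ and $g_h(x)=1-e^{-hx}$. For $s\ge-1$ and $p=(1-s\sigma)p_c$, put $M(s,h)=\sigma^{-1}\EE_p\,g_h(X)$. Then $\partial_hM=\sigma^{-1}\EE_pf_h(X)$. Russo's formula, averaged over the root $o$, gives
\[-\partial_sM=\kappa\,M\,\partial_hM,\qquad\kappa(s,h)=\frac{p_cd}{1-p}\,\mathcal R(f_h,g_h),\]
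with $\mathcal R$ evaluated at parameter $p$. By (T1), $0\le\kappa\le C$. Let $H(s,\cdot)$ be the inverse function of $M(s,\cdot)$. Then
\begin{equation}\label{burgers}
\partial_sH(s,m)=m\,\kappa(s,H(s,m)).
\end{equation}

Fix $s>0$ and let $z=\sigma\chi(p)\in[1/(5Ks),K/s]$. By (T2),
\[z-hz^3\le\partial_hM\le z,\qquad|\partial_h^2M|\le z^3,\qquad|\partial_h^3M|\le3z^5.\]
In particular $\partial_hM\ge z/2$ for $h\le1/(2z^2)$. The formula $H'''=(3M''^2-M'M''')/M'^5$ for an inverse function now gives
\begin{equation}\label{third}
H(s,m)\le Csm\quad\text{and}\quad|\partial_m^3H(s,m)|\le C/s\qquad\text{for }m\le s/(4K),
\end{equation}
with $C$ independent of $s$. Lemma \ref{apriori}(b) gives $M(0,h)\le C\sqrt h$. As $H$ increases in $s$, it follows that
\begin{equation}\label{quadratic}
cm^2\le H(0,m)\le H(4Km,m)\le Cm^2.
\end{equation}
It also follows that, for fixed $s,m>0$, the number $h=H(s,m)$ stays in a compact subset of $(0,\infty)$. At this $h$ we have $\EE_pg_h(X)=m\sigma$, and $\EE_pf_h(X)\ge\sigma/H(s,m+1)$ by concavity of $M(s,\cdot)$.

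We may therefore apply Lemma \ref{factor} with $\eta=s$, once in each argument of the symmetric function $\mathcal R$. This gives $\kappa(s,H(s,m))-\kappa(s,H(s,1))\to0$. By \eqref{burgers} and dominated convergence,
\[H(0,m)=H(s,m)-m\,\big(H(s,1)-H(0,1)\big)+o(1).\]
The functions $H(0,\cdot)$ are convex and locally bounded, so they converge pointwise along a subsequence. Fix finitely many values of $m$. By the last display, \eqref{third} and Taylor's theorem, the limit is within $O(1/s)$ of a linear combination of $m$ and $m^2$ at these values. Since $s$ is arbitrary, the limit is such a combination. By \eqref{quadratic}, it is a positive multiple of $m^2$.

By \eqref{burgers}, $H(s,\cdot)$ has the same limit whenever $s=o(1)$. So there is $a\in(0,\infty)$ such that, for such $s$,
\[M(s,h)\to2a\sqrt{\pi h}=a\int_0^\infty(1-e^{-hx})\,x^{-3/2}\,dx\qquad(h\ge0).\]
The measure $\sigma^{-1}(1-e^{-x})\,\PP_p(X\in dx)$ has Laplace transform $M(s,h+1)-M(s,h)$. It therefore converges weakly on $[0,\infty)$ to the atomless measure $a(1-e^{-x})x^{-3/2}dx$. This proves the proposition.
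\end{proof}

\subsection{Proof of Proposition \ref{soft}}

We first work at $q=(1-\eta\sigma)p_c$ with the penalty $\varphi=\varphi_{t,b}$. The quantities $P_W,Q_W,Z(W),\Phi_W$ refer to these choices, and constants may depend on $\eta$ and $t$.

Let $\gamma=(\sigma\tau^4(o,o))^{1/2}$, which tends to zero by Lemma \ref{apriori}(c), and let $m=\lceil\gamma n/k\rceil$. Independently of the labels, sample a configuration from $Q_V$ and independent uniform vertices $v_1,v_2,\dots$ Let $W_i$ be what remains of $V$ after removing the clusters of $v_1,\dots,v_i$ in this sample. Given what has been removed, the sample has law $Q_{W_i}$ on $W_i$. Finally, let $W=W_\iota$, where $\iota$ is independent and uniform on $\{0,\dots,m-1\}$. Stochastic domination and (T3) give
\begin{equation}\label{loss}
\EE|V\setminus W|\le\frac{\gamma n\chi}{k}=o(n\sigma),\qquad\frac1n\sum_x\EE|\CC_u(x)\setminus\CC_u^W(x)|\le\frac{\chi^2}{n}\,\EE|V\setminus W|=o(1/\sigma).
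\end{equation}
By Lemma \ref{lip}, the random function $\Lambda=(k/L)\Phi_W$ is admissible.

\begin{lem}\label{pin}
The function $\Lambda=(k/L)\Phi_W$ satisfies \eqref{additive}.
\end{lem}

\begin{proof}
Fix $u$ and $\eps$, and let constants depend on them.

\emph{Step 1: a supermartingale.} Let $v\in W'\subseteq V$ and $S\subseteq V$. By \eqref{cavity},
\[\sum_{T\ni v}Q_{W'}(T)\,e^{\Phi_{W'\setminus T}(S)}=\sum_{T\ni v}P_{W'}(T)\,e^{-\varphi(|T|)}\frac{Z(W'\setminus(S\cup T))}{Z(W')}\le\frac{Z(W'\setminus S)}{Z(W')}=e^{\Phi_{W'}(S)}.\]
For the inequality, compute $Z(W'\setminus S)$ by sampling from $P_{W'}$ and then deleting $S$. Condition on the cluster $T$ of $v$ before the deletion. By superadditivity, the pieces of $T\setminus S$ have total penalty at most $\varphi(|T|)$. By Jensen's inequality, it follows that $\Phi_{W_i}(S)$ is a supermartingale in $i$.

Fix $x$, condition on the labels, and put $S_i=\CC_u^{W_i}(x)$ and $Y_i=\Phi_{W_i}(S_i)$. The sets $S_i$ decrease and $\Phi$ is increasing in its argument, so $Y_i$ is also a supermartingale. It takes values in $[0,\bar Y]$, where $\bar Y=L|S_0|/k$. Since $\bar Y-Y_i$ is a non-negative submartingale,
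\[\EE\sum_i(Y_{i+1}-Y_i)^2\le\sum_i\EE\big[(\bar Y-Y_{i+1})^2-(\bar Y-Y_i)^2\big]\le\bar Y^2.\]
Let $T_i=W_i\setminus W_{i+1}$. Then
\[\Phi_{W_i}(S_{i+1}\cup T_i)-\Phi_{W_i}(T_i)-\Phi_{W_i}(S_{i+1})=(Y_{i+1}-Y_i)+\big(\Phi_{W_i}(S_i)-\Phi_{W_i}(S_{i+1})\big).\]
The last bracket is non-negative, and its sum over $i$ is at most $\bar Y$. Now average over the labels as well. The squares of the left sides have expected sum at most $4\EE\bar Y^2\le C\chi^3/k^2\le C\sigma$.

Given the past, $T_i$ equals a given non-empty set $T$ with probability $|T|Q_{W_i}(T)/n$. Write $P^u$ for percolation at $q_u$. Summing over $x$ and averaging over $i<m$ gives
\[\EE\sum_{S,T}|S||T|\,Q_W(T)\,P^u_{W\setminus T}(S)\,\big(I(S,T)/k\big)^2\le Cn^2\sigma/m.\]
If $|I(S,T)|>\eps k$, then both $S$ and $T$ have at least $\eps k/2$ vertices. Hence
\begin{equation}\label{fewpairs}
\EE\sum_{S,T}Q_W(T)\,P^u_{W\setminus T}(S)\,\one_{\{|I(S,T)|>\eps k\}}\le Cn\sigma^3/\gamma.
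\end{equation}

\emph{Step 2: adjacent clusters inside $W$.} Let $e(S,T)$ be the number of edges of $G$ between $S$ and $T$. We claim that
\begin{equation}\label{inW}
\EE\sum_{S,T}P^u_W(T)\,P^u_{W\setminus T}(S)\,e(S,T)\,\one_{\{|I(S,T)|>\eps k\}}=o(nd\sigma^2).
\end{equation}
This is \eqref{additive} with the clusters $\CC_u^W$ in place of $\CC_u$.

Let $J$ be a large constant. Call $T$ \emph{good} if $|T|\le Jk$ and $P^u_W(T)\le JP_W(T)$. By Lemma \ref{apriori}(b) and (T5), where $\mathrm{KL}\le C\sigma$, the cluster $\CC_u^W(x')$ of a vertex $x'\in W$ fails to be good with probability at most $C\sigma/\log J$. Given this cluster, a different cluster $\CC_u^W(x)$ has at least $\eps k/2$ vertices with probability at most $C\sigma$. So the sets $T$ that are not good contribute at most $Cnd\sigma^2/\log J$ to \eqref{inW}.

For good $T$, formula \eqref{cavity} gives $P^u_W(T)\le Je^{tJ}Q_W(T)$. Also, by (T1), (T2) and Cauchy--Schwarz,
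\[\sum_{S,T}P^u_W(T)\,P^u_{W\setminus T}(S)\,e(S,T)^2|S||T|\le\chi^2\sum_{x\sim x'}\sum_{v\sim v'}\tau^2(x,v)\,\tau^2(x',v')\le nd^2\chi^2\tau^4(o,o),\]
where the middle sums are over ordered pairs. If we drop the factor $|S||T|$ and restrict to $|S|,|T|\ge\eps k/2$, the sum is at most $Cnd^2\sigma\gamma^2$. By Cauchy--Schwarz and \eqref{fewpairs}, the good sets contribute to \eqref{inW} at most
\[C_J\,(n\sigma^3/\gamma)^{1/2}(nd^2\sigma\gamma^2)^{1/2}=C_J\,nd\sigma^2\sqrt\gamma.\]
Letting $n\to\infty$ and then $J\to\infty$ proves \eqref{inW}.

\emph{Step 3: returning to $V$.} Suppose that $\CC_u(x)\ne\CC_u(x')$ and $|I(\CC_u(x),\CC_u(x'))|>2\eps k$. Then both clusters have more than $\eps k$ vertices. Either $|I(\CC_u^W(x),\CC_u^W(x'))|>\eps k$, or one of the clusters loses at least $\eps k/4$ vertices on restriction to $W$. The first case is covered by \eqref{inW}. By (T1), \eqref{loss} and Markov's inequality, the second has average probability $o(\sigma)\cdot C\sigma$.
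\end{proof}

\begin{proof}[Proof of Proposition \ref{soft}]
Write $\psi(S)=(|S|/k-b)_+$ and define
\[F_n(t)=\min_\lambda\;\EE_q\sum_\CC\big(e^{\lambda|\CC|/k-t\psi(\CC)}-1-\lambda|\CC|/k\big).\]
The expression is strictly convex in $\lambda$. With $w(S)=e^{\lambda|S|/k-t\psi(S)}$, the minimizer is determined by
\begin{equation}\label{mass}
\EE_q\,w(\CC(o))=1.
\end{equation}
It therefore lies in $[0,t]$, and we fix this $\lambda$ from now on. Then $w\le e^t$, and $F_n'(t)=-\EE_q\sum_\CC\psi(\CC)w(\CC)$. On the other hand, $\partial_t\log Z_q(\varphi_{t,b})=-\sum_SQ_V(S)\psi(S)$. We show that these derivatives differ by $o(n\sigma^3)$.

\emph{Step 1: convexity.} Lemmas \ref{linear} and \ref{pin}, together with \eqref{loss}, give a function $y:V\to[-L/k,L/k]$, determined by $W$, such that
\begin{equation}\label{lin}
\EE\sum_SP_W(S)\,|S|\,|\Phi_W(S)-y(S)|=o(n\sigma).
\end{equation}
Put $\tilde Q_W(S)=P_W(S)w(S)$. By \eqref{cavity},
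\begin{align*}
\Delta&:=\sum_S\big(Q_W(S)-\tilde Q_W(S)\big)\log\frac{Q_W(S)}{\tilde Q_W(S)}\\
&\phantom{:}=\sum_S(Q_W-\tilde Q_W)(S)\,\big(\Phi_W(S)-y(S)\big)+\sum_S(Q_W-\tilde Q_W)(S)\,\big(y(S)-\lambda|S|/k\big).
\end{align*}

Consider the first sum. If $|S|\le Jk$, then $|Q_W(S)-\tilde Q_W(S)|\le C_JP_W(S)|S|/k$. By \eqref{lin}, these terms contribute $o(n\sigma^3)$ in expectation. By stochastic domination, the terms with $|S|>Jk$ contribute at most $C(n/k)\,\PP_q(|\CC(o)|>Jk)\le Cn\sigma^3/\sqrt J$. As $J$ is arbitrary, the first sum has expectation $o(n\sigma^3)$.

For the second sum we use that $\sum_{S\ni v}Q_W(S)=1$ for each $v\in W$. By \eqref{mass}, the sum equals
\[\sum_{v\in W}\big(y(v)-\lambda/k\big)\,\EE_q\big[w(\CC(v))-w(\CC^W(v))\bigm|W\big].\]
The function $w$ is $C/k$-Lipschitz in $|S|$. By \eqref{loss}, the expectation of this sum is $o(n/(k^2\sigma))=o(n\sigma^3)$. We conclude that $\EE\Delta=o(n\sigma^3)$.

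\emph{Step 2: the derivatives agree.} Since $(x-x')\log(x/x')\ge(x-x')^2/(x+x')$ for $x,x'>0$, Cauchy--Schwarz gives
\[\Big(\sum_S(Q_W-\tilde Q_W)(S)\,\psi(S)\Big)^2\le\Delta\sum_S(Q_W+\tilde Q_W)(S)\frac{|S|^2}{k^2}\le C\Delta\,\frac{n\chi}{k^2}\le C\Delta\,n\sigma^3.\]
So $\EE\sum_SQ_W(S)\psi(S)$ and $\EE\sum_S\tilde Q_W(S)\psi(S)$ differ by $o(n\sigma^3)$. The first differs from $\sum_SQ_V(S)\psi(S)$ only through the removed clusters, hence by at most $\EE|V\setminus W|/k=o(n\sigma^3)$. The second differs from $-F_n'(t)$ by $o(n\sigma^3)$. This follows from \eqref{loss}, because $\psi(S)w(S)/|S|$ is $C/k^2$-Lipschitz in $|S|$.

Thus the two derivatives differ by $o(n\sigma^3)$ for each fixed $t$. Both are at most $e^t(n/k)\,\PP_q(|\CC(o)|\ge k/2)\le Ce^tn\sigma^3$ in absolute value, with $C$ independent of $t$. Both functions vanish at $t=0$. By dominated convergence,
\begin{equation}\label{free}
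\log Z_q(\varphi_{t,b})=F_n(t)+o(n\sigma^3).
\end{equation}

\emph{Step 3: from $q$ to $p$.} Fix $t$ and $b$. Since \eqref{free} holds for each fixed $\eta>0$, it also holds for some sequence $\eta=\eta_n\to0$. Then $|p-q|=o(\sigma/d)$, so Lemma \ref{lip} gives $\log Z_p(\varphi_{t,b})=\log Z_q(\varphi_{t,b})+o(n\sigma^3)$. Finally,
\[\frac{F_n(t)}{n\sigma^3}=\min_{0\le\lambda\le t}\sigma^{-1}\EE_q\Big[\frac{e^{\lambda X-t(X-b)_+}-1-\lambda X}{X}\Big].\]
The integrand and its $\lambda$-derivative are $O(X\wedge1)$, uniformly in $\lambda\in[0,t]$. By Proposition \ref{size}, the right side tends to $a\Gamma(t,b)$.
\end{proof}

\subsection{The examples and proof of Corollary \ref{lattice}}\label{examples}

\paragraph{Tori.} Write $\|x\|=1\vee\|x\|_\infty$, and let $p=(1-s)p_c(\mathbb{Z}^D)$. In the stated dimensions, the two-point function $\bar\tau_p$ of $\mathbb{Z}^D$ satisfies $\bar\tau_p(x)\le C\|x\|^{2-D}$ and $\sum_x\bar\tau_p(x)\le C/s$; see \cite{HMS} for the original references. Hutchcroft, Michta and Slade \cite[Theorem 1.3 and its corollaries]{HMS} prove that on the torus
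\[\tau_p(0,x)\le\bar\tau_p(x)+C/(sn)\qquad\text{and}\qquad\chi(p_c)\ge cn^{1/3}.\]
Summing over $x$ gives (H1). Convolving three copies of the first bound gives $\nabla_p(0,x)\le C\|x\|^{6-D}+C/(s^3n)$. This is (H2) with $\delta_i=Ci^{6/D-1}$.

\paragraph{Hamming graphs.} Here $p_c$ is defined by $\chi(p_c)=c_0n^{1/3}$ for a small constant $c_0$. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS1,BCHSS2} prove that $p_cd\to1$, that $\chi((1-s)p_c)\le C/s$, and that
\[\nabla_p(x,y)\le\one_{\{x=y\}}+C/d+10\chi(p)^3/n\qquad(p\le p_c).\]
Since $d\ge\log_2n$, conditions (H1) and (H2) hold with $\delta_i=C/\log(i+1)$.

\begin{proof}[Proof of Corollary \ref{lattice}]
Fix $k\ge2$. Packing a large box with smaller ones gives $F_r(k)\le F_{r'}(k)^{\lfloor r/r'\rfloor^D}$, so the limit exists. The torus is the box with $O(r^{D-1})$ extra edges. Hence $F_r(k)$ and the corresponding probability on the torus differ by a factor $e^{O(r^{D-1})}$. By local convergence, $r^{-D}\EE N_k$ on the torus tends to $\EE[|\CC(0)|^{-1};|\CC(0)|\ge k]$ as $r\to\infty$. Now apply Theorem \ref{main} with $r=r(k)$ growing sufficiently fast.
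\end{proof}

\section{An upper bound for arbitrary graphs}\label{secgeneral}

\begin{proof}[Proof of Theorem \ref{general}]
List the non-empty members of $\mathcal{A}$ as $S_1,\dots,S_m$, in order of non-increasing size. Every initial segment of this list is closed under taking supersets. Let $\mathcal{E}_i$ be the event that $S_i$ is a cluster, and let $\mathcal{D}_i$ be the event that none of $S_1,\dots,S_i$ is a cluster. By the first sentence of (T1), which holds on any graph,
\[\PP(\mathcal{E}_i\cap\mathcal{D}_{i-1})=\PP(\mathcal{E}_i)\,P_{V\setminus S_i}(\mathcal{D}_{i-1}).\]
Each cluster of a configuration restricted to $V\setminus S_i$ lies inside a cluster of the full configuration. If the former belongs to $\{S_1,\dots,S_{i-1}\}$, then so does the latter. Therefore $P_{V\setminus S_i}(\mathcal{D}_{i-1})\ge\PP(\mathcal{D}_{i-1})$, and
\[\PP(\mathcal{D}_i)=\PP(\mathcal{D}_{i-1})-\PP(\mathcal{E}_i\cap\mathcal{D}_{i-1})\le\big(1-\PP(\mathcal{E}_i)\big)\PP(\mathcal{D}_{i-1}).\]
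Iterating gives $\PP(N=0)\le\prod_i(1-\PP(\mathcal{E}_i))\le e^{-\EE N}$.
\end{proof}

\end{document}
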